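\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.75cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\cc}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\calo}{\mathcal O}
\newcommand{\cusp}{\mathrm{cusp}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\title[Cuspidal cohomology over totally imaginary fields]{Nilpotent orbits, theta towers, and the range of cuspidal cohomology over totally imaginary fields}
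\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F75; Secondary 11F27, 11F30, 11F70}
\keywords{Cuspidal cohomology, nilpotent orbit, theta correspondence, unitary group}

\begin{document}

\begin{abstract}
We determine the degrees in which congruence subgroups of a special unitary group in $n\geq 7$ variables over a totally imaginary field have cuspidal cohomology, when the quadratic extension comes from a CM field. These degrees fill an explicit interval around the middle degree. Its length has order $n^{3/2}$, while the symmetric space has dimension of order $n^2$.

The vanishing outside this interval holds for every quadratic extension, and has analogues for symplectic and orthogonal groups. The classes inside it are constructed by iterating the theta correspondence at first occurrence. The endoscopic classification is not used.
\end{abstract}

\maketitle
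\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a connected semisimple group over a number field $F$, let $\Gamma\subset G(F)$ be a congruence subgroup, and let $M$ be a finite-dimensional representation of $G_\infty=G(F\otimes\mathbb R)$. The cuspidal cohomology
\[
H^q_{\cusp}(\Gamma,M)=H^q\left(\fg_\infty,K_\infty;L^2_{\cusp}(\Gamma\backslash G_\infty)^\infty\otimes M\right)
\]
is the part of $H^q(\Gamma,M)$ represented by cusp forms. A basic problem is to decide in which degrees $q$ it can be non-zero as $\Gamma$ shrinks. Tempered representations contribute only to a short interval around the middle degree. For $\SL_n$, whose cusp forms are generic, nothing else occurs. The other classical groups carry non-tempered cusp forms, and the question is how far from the middle these can reach.

The classification of Vogan and Zuckerman \cite{VZ} gives a vanishing range that grows linearly with the rank. Li and Schwermer \cite{LS} enlarged it for classical groups by using Li's theorem \cite{L1} that cusp forms are non-singular in the sense of Howe. In the other direction, theta lifts have long been used to produce classes of low degree; see \cite{BW} and \cite{L2}.

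In this paper $F$ is totally imaginary, with $r$ complex places. Let $E/F$ be a quadratic extension, let $V$ be a Hermitian space of dimension $n$ over $E$, and take $G=\SU(V)$. Then $G_\infty\cong\SL_n(\cc)^r$. The symmetric space has dimension $r(n^2-1)$, and tempered cohomology begins in degree $rn(n-1)/2$. Non-singularity alone cannot exclude degrees above $rn^2/4$. Indeed, for $n$ even, the cohomological representation induced from a character of the Levi subgroup of type $(n/2,n/2)$ is non-singular and has cohomology in degree $n^2/4$.

We solve the problem for these groups. Define integers $p(n)$ and $d(n)$ by
\begin{equation}\label{eqn: d}
p(n)=\lfloor\sqrt{4n+3}\rfloor-1,\qquad d(0)=0,\qquad d(n)=p(n)\,(n-p(n))+d(n-p(n)).
\end{equation}
We say that $E/F$ \emph{comes from a CM field} if $E=FE_0$ for a CM field $E_0$ whose maximal totally real subfield lies in $F$. Every $F$ has infinitely many such extensions, for example $F(\sqrt{-D})$ with $D$ a positive integer such that $\sqrt{-D}\notin F$.

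\begin{Thm}\label{Thm: main}
Let $F$ be totally imaginary, let $V$ be any Hermitian space of dimension $n\geq2$ over a quadratic extension $E/F$, and let $G=\SU(V)$.
\begin{enumerate}
\item\label{part a} If $H^q_{\cusp}(\Gamma,M)\neq0$ for some congruence subgroup $\Gamma$ and some $M$, then
\begin{equation}\label{eqn: range}
r\,d(n)\leq q\leq r\,(n^2-1-d(n)).
\end{equation}
\item\label{part b} Suppose that $n\geq7$ and that $E/F$ comes from a CM field. Then there is a congruence subgroup $\Gamma$ such that $H^q_{\cusp}(\Gamma,\cc)\neq0$ for every $q$ satisfying \eqref{eqn: range}.
\end{enumerate}
\end{Thm}

One has
\[
d(n)=\tfrac12n^2-\tfrac23n^{3/2}+O(n).
\]
So the proportion of degrees carrying cuspidal cohomology tends to zero, although the range is much wider than the tempered one. Here are some values.
\[
\begin{array}{c|cccccc}
n&7&8&9&10&11&12\\\hline
d(n)&14&19&23&31&38&44\\
n(n-1)/2&21&28&36&45&55&66
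\end{array}
\]

Part (\ref{part a}) comes from a bound valid for every semisimple group, Theorem \ref{Thm: general}. For the other classical families it gives the following.

\begin{Thm}\label{Thm: Sp SO}
Let $F$ be totally imaginary, and let $G$ be $\Sp(V)$ or $\Spin(V)$, where $V$ is a symplectic or quadratic space over $F$ of dimension $N\geq3$. If $H^q_{\cusp}(\Gamma,M)\neq0$ for some congruence subgroup $\Gamma$ and some $M$, then
\[
\left|q-\tfrac12 r\dim G\right|\leq r\left(\tfrac13N^{3/2}+\tfrac52N\right).
\]
\end{Thm}

\begin{Rem}
We do not prove that Theorem \ref{Thm: Sp SO} is sharp. In Theorem \ref{Thm: main} (\ref{part b}), the hypothesis on $E/F$ serves only to provide a Hecke character of a particular infinity type. We say nothing about non-vanishing without it.
\end{Rem}

The vanishing statements rest on Fourier coefficients attached to nilpotent orbits. Gomez, Gourevitch and Sahi \cite{GGS}, extending work of M\oe glin \cite{Mo} and Ginzburg, Rallis and Soudry \cite{GRS}, showed that a cusp form has a non-zero coefficient attached to an $F$-distinguished orbit. Over a totally imaginary field, anisotropic forms have bounded dimension, so the Jordan blocks of such an orbit have bounded multiplicities. This observation is due to Jiang and Liu \cite{JL1} for symplectic groups, and they used it in \cite{JL2} to find Arthur packets without cuspidal members. We transfer the constraint to the archimedean places by an argument of Matumoto \cite{Ma}, and there it bounds the cohomological degree.

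For non-vanishing, we start from the trivial representation of a small anisotropic group and lift it repeatedly, always stopping at the first occurrence. The same pattern produces the cuspidal unipotent representations of finite classical groups \cite{AM}. The difficulty is to know where each global first occurrence lies. We bound it from above by the vanishing theorem itself, so that no non-vanishing of $L$-values or local zeta integrals is needed. We bound it from below by the conservation relation at one place. For most $n$ there is one step at which the conservation relation does not apply, and there we delay the first occurrence by forcing a central Hecke $L$-value to vanish. This last device is familiar in low rank from \cite{PS} and \cite{GR}.

Section \ref{Section: Notation} fixes notation and treats the partitions behind \eqref{eqn: d}. Section \ref{Section: complex} concerns representations of complex groups, and Section \ref{Section: Fourier} concerns Fourier coefficients. Theorem \ref{Thm: main} (\ref{part a}) and Theorem \ref{Thm: Sp SO} are proved in Section \ref{Section: vanishing}. In Section \ref{Section: theta} we state the results we need on the theta correspondence, and in Section \ref{Section: tower} we locate the first occurrences. Theorem \ref{Thm: main} (\ref{part b}) is proved in Section \ref{Section: nonvanishing}. A lemma on root numbers is deferred to Appendix \ref{Appendix A}.

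\section{Notation}\label{Section: Notation}

Throughout, $F$ is totally imaginary, $\A$ is its ring of adeles, and $\psi$ is a non-trivial character of $F\backslash\A$. For a quadratic extension $E/F$, we write $c$ for its non-trivial automorphism and $\omega$ for the associated quadratic character of $\A^\times$. Parabolic induction is normalized. For $b\geq1$ we put
\[
I(b)=\left\{\tfrac{b-1}2,\tfrac{b-3}2,\ldots,\tfrac{1-b}2\right\}.
\]

\subsection{Formalism on partitions}
Partitions $\nu=(\nu_1\geq\nu_2\geq\cdots)$ are extended by zeros and ordered by dominance. The transpose $\nu\mapsto\nu^t$ reverses this order, and $\sum\nu_j^2$ is an increasing function of $\nu$. For $p\geq-1$ set
\[
s(p)=p+(p-2)+(p-4)+\cdots=\lfloor(p+1)^2/4\rfloor,
\]
where only positive terms are summed. The integer $p(m)$ of \eqref{eqn: d} is the largest $p$ with $s(p)\leq m$. Write
\[
m^-=m-p(m).
\]
Let $\beta(n)$ be the partition of $n$ with parts $p(n),p(n^-),p(n^{--}),\ldots$. For instance, $\beta(9)=(5,3,1)$, $\beta(10)=(5,3,2)$ and $\beta(11)=(5,4,2)$. By \eqref{eqn: d},
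\begin{equation}\label{eqn: d beta}
2d(n)=n^2-\sum_j\beta(n)_j^2 .
\end{equation}

\begin{Lem}\label{Lem: partitions}
\begin{enumerate}
\item\label{p1} The function $m\mapsto m^-$ is non-decreasing, and $(m+2)^->m^-$ for $m\geq1$.
\item\label{p2} Let $p=p(m)\geq2$. Either $p(m^-)=p-2$, or $p(m^-)=p-1$ and $m^-=s(p-1)$. Moreover $s(p)^-=s(p-2)$.
\item\label{p3} If $\nu$ is a partition of $n$ with $\nu_j-\nu_{j+1}\leq2$ for all $j\geq 1$, then $\nu\leq\beta(n)$.
\end{enumerate}
\end{Lem}

\begin{proof}
We have $s(p+1)-s(p)=\lfloor p/2\rfloor+1$, which is at least $1$ for $p\geq0$ and at least $2$ for $p\geq2$. So $p(m+1)-p(m)\leq1$ for $m\geq0$, and $p(m+2)-p(m)\leq1$ for $m\geq1$. This gives (\ref{p1}).

Since $s(p)=p+s(p-2)$, the inequalities $s(p)\leq m\leq s(p+1)-1$ become $s(p-2)\leq m^-\leq s(p-1)$. This gives (\ref{p2}).

For (\ref{p3}), let $T_j=\nu_j+\nu_{j+1}+\cdots$. The hypothesis gives $T_j\geq s(\nu_j)$, so $\nu_j\leq p(T_j)$ and $T_{j+1}\geq T_j^-$. By (\ref{p1}) and induction, each $T_j$ is at least the corresponding tail sum of $\beta(n)$.
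\end{proof}

By (\ref{p2}), the parts of $\beta(n)$ decrease in steps of $2$, with at most one exception. The largest is $2\sqrt n+O(1)$. Hence $\sum\beta(n)_j^2=\frac43n^{3/2}+O(n)$, which gives the asymptotic formula for $d(n)$ in the introduction.

\section{Local Theory at a Complex Place}\label{Section: complex}

In this section $G$ is a connected complex reductive group, $\fg$ is its complex Lie algebra, and $B$ is a non-degenerate invariant symmetric form on $\fg$. All dimensions are complex dimensions. For a parabolic subgroup $P=LU$, the Richardson orbit $\calo_P$ is the dense orbit in $G\cdot\fu$. It has dimension $2\dim U$. If $G=\GL_n(\cc)$ and the block sizes of $L$ form the partition $b$, then $\calo_P$ has Jordan type $b^t$; see \cite{CM}.

\subsection{Cohomological representations}
The following is due to Enright \cite{E}; see also \cite{VZ}. We abbreviate the relative Lie algebra cohomology of the real Lie group $G$ by $H^q(\pi\otimes M)$.

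\begin{Thm}\label{Thm: Enright}
Suppose that $G$ is semisimple.
\begin{enumerate}
\item Let $\pi$ be an irreducible unitary representation with $H^q(\pi\otimes M)\neq0$ for some finite-dimensional $M$. Then $\pi\cong\Ind_P^G(\chi)$ for a parabolic subgroup $P=LU$ and a unitary character $\chi$ of $L$, with
\[
\dim U\leq q\leq\dim G-\dim U.
\]
\item Let $\Delta$ be the determinant of $L$ acting on $\fu$. Then $\pi_P=\Ind_P^G(\Delta/|\Delta|)$ is irreducible, and
\[
H^q(\pi_P)\cong H^{q-\dim U}(L_c,\cc),
\]
where $L_c$ is a maximal compact subgroup of $L$.
\end{enumerate}
\end{Thm}

\subsection{Generalized Whittaker functionals}
The complexification of the real Lie algebra of $G$ is a product of a holomorphic and an antiholomorphic copy of $\fg$. We let $U(\fg)$ act on smooth vectors through the holomorphic copy. An $\mathfrak{sl}_2$-triple $(e,h,f)$ defines a grading $\fg=\bigoplus\fg_j$ with $f\in\fg_{-2}$. The next result is a case of Matumoto's theorem \cite{Ma}, and we include the short argument.

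\begin{Prop}\label{Prop: Matumoto}
Let $\pi=\Ind_P^G(\chi)$ with $\chi$ a character. Suppose that there are $\kappa\in\cc^\times$ and a non-zero linear form $\ell$ on the smooth vectors of $\pi$ such that
\[
\ell(Xu)=\kappa B(f,X)\,\ell(u)\qquad\text{for all }X\in\fg_{\geq2}\text{ and all }u .
\]
Then $f\in\overline{\calo}_P$.
\end{Prop}

\begin{proof}
Let $J\subset U(\fg)$ be the annihilator of $\pi$. The algebra $U(\fg)$ acts on $\pi$ through holomorphic twisted differential operators on $G/P$. So the variety of $\operatorname{gr}J$, viewed in $\fg$ by means of $B$, is contained in $\overline\calo_P$ \cite{BB}. It therefore suffices to show that the symbol of every element of $J$ vanishes at $f$.

Suppose that $D\in J$ has degree $k\geq1$ and that its symbol $\sigma$ satisfies $\sigma(f)\neq0$. Since $B(f,\fg_j)=0$ for $j\neq2$, only the component of $\sigma$ of $h$-weight $2k$ contributes to $\sigma(f)$. As $J$ is stable under $\operatorname{ad}h$, we may assume that $D$ has weight $2k$.

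Expand $D$ in Poincar\'e--Birkhoff--Witt monomials $X_1\cdots X_j$, with $j\leq k$ and with the $X_i$ homogeneous of non-increasing weights. The weights in each monomial add up to $2k$. So either $X_1$ has weight at least $3$, or $j=k$ and every $X_i$ has weight $2$. In the first case $\ell(X_1\cdots X_ju)=0$. The monomials of the second kind give
\[
0=\ell(Du)=\kappa^k\sigma(f)\,\ell(u)
\]
for all $u$, which is a contradiction.
\end{proof}

\section{Fourier Coefficients of Cusp Forms}\label{Section: Fourier}

Now let $G$ be a connected reductive group over $F$. Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple in $\Lie(G)(F)$, or the zero triple. Put $N_f=\exp(\fg_{\geq2})$ and $\psi_f(\exp X)=\psi(B(f,X))$. The associated Fourier coefficient of an automorphic form $\varphi$ is
\[
\mathcal F_f(\varphi)=\int_{N_f(F)\backslash N_f(\A)}\varphi(u)\,\overline{\psi_f(u)}\,du.
\]
The element $f$ is called \emph{$F$-distinguished} if it does not lie in the Lie algebra of a Levi subgroup of a proper parabolic $F$-subgroup.

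\begin{Thm}[{\cite[Section 8]{GGS}}]\label{Thm: GGS}
Let $\pi$ be a cuspidal automorphic representation of $G(\A)$. Then there is an $F$-distinguished nilpotent element $f$ such that $\mathcal F_f$ is non-zero on $\pi$.
\end{Thm}

More precisely, it is shown there that every maximal orbit with a non-zero coefficient is $F$-distinguished.

\begin{Cor}\label{Cor: local-global}
Let $\pi$ be an irreducible cuspidal representation of $G(\A)$. Suppose that $\pi_v\cong\Ind_P^{G(F_v)}(\chi)$ at an archimedean place $v$, with $\chi$ a character. Then $\overline\calo_P$ contains an $F$-distinguished element of $\Lie(G)(F)$.
\end{Cor}

\begin{proof}
Take $f$ as in Theorem \ref{Thm: GGS}, and a pure tensor on which $\mathcal F_f$ does not vanish. Fixing its components away from $v$, we obtain a non-zero form $\ell$ on the smooth vectors of $\pi_v$. It transforms under $N_f(F_v)$ by $\psi_f$. Differentiating along the holomorphic copy of the Lie algebra gives the hypothesis of Proposition \ref{Prop: Matumoto}.
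\end{proof}

The next lemma is the place where it matters that $F$ has no real embedding. For symplectic groups, compare \cite[Theorem 5.3]{JL1}.

\begin{Lem}\label{Lem: multiplicities}
Let $f$ be $F$-distinguished, and let $m_j$ be the number of its Jordan blocks of size $j$ on $V$.
\begin{enumerate}
\item If $G=\U(V)$ or $\SU(V)$, then $m_j\leq2$ for all $j$.
\item If $G=\Sp(V)$, then $m_j=0$ for odd $j$ and $m_j\leq4$ for even $j$.
\item If $G=\Spin(V)$, then $m_j=0$ for even $j$ and $m_j\leq4$ for odd $j$.
\end{enumerate}
\end{Lem}

\begin{proof}
Under the triple, $V=\bigoplus_jY_j\otimes S_j$, where $S_j$ is the irreducible representation of dimension $j$ and $\dim Y_j=m_j$. Each $Y_j$ carries a non-degenerate form, whose isometries centralize the triple. In (1) this form is Hermitian or skew-Hermitian. In (2) and (3) it is alternating or symmetric according to the parity of $j$; it is alternating exactly when the lemma asserts $m_j=0$.

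If some $Y_j$ were isotropic, then $f$ would be centralized by a non-central $F$-split torus, and would not be $F$-distinguished. So every $Y_j$ is anisotropic. An anisotropic alternating space is zero. By the Hasse--Minkowski theorem, an anisotropic quadratic space over the totally imaginary field $F$ has dimension at most $4$. A Hermitian space of dimension $m$ over $E$ is a quadratic space of dimension $2m$ over $F$, so it is isotropic if $m\geq3$.
\end{proof}

\section{Vanishing Statements}\label{Section: vanishing}

For $G$ semisimple over $F$, let $\delta(G)$ be half the least dimension of the geometric orbit of an $F$-distinguished nilpotent element.

\begin{Thm}\label{Thm: general}
Let $G$ be a connected semisimple group over a totally imaginary field $F$. If $H^q_{\cusp}(\Gamma,M)\neq0$ for a congruence subgroup $\Gamma$, then
\[
r\,\delta(G)\leq q\leq r\,(\dim G-\delta(G)).
\]
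\end{Thm}

\begin{proof}
We may assume that $M=\bigotimes_vM_v$ is irreducible. There is an irreducible cuspidal representation $\pi$ of $G(\A)$ such that $\pi_\infty\otimes M$ has cohomology in degree $q$. By the K\"unneth formula, $q=\sum_vq_v$ with $H^{q_v}(\pi_v\otimes M_v)\neq0$.

By Theorem \ref{Thm: Enright}, $\pi_v$ is induced from a character of some $P_v=L_vU_v$, with $\dim U_v\leq q_v\leq\dim G-\dim U_v$. By Corollary \ref{Cor: local-global}, $2\dim U_v=\dim\calo_{P_v}\geq2\delta(G)$. Now sum over $v$.
\end{proof}

\subsection{Unitary groups}
Let $V$ be Hermitian of dimension $n$, and let $f$ be $F$-distinguished of Jordan type $\lambda$. Put $\nu=\lambda^t$. Then $\nu_j-\nu_{j+1}=m_j\leq2$, so Lemma \ref{Lem: partitions} (\ref{p3}) gives
\begin{equation}\label{eqn: nu beta}
\nu\leq\beta(n).
\end{equation}
The orbit of $f$ has dimension $n^2-\sum\nu_j^2$, which is at least $2d(n)$ by \eqref{eqn: d beta}. So $\delta(\SU(V))\geq d(n)$, and Theorem \ref{Thm: main} (\ref{part a}) follows from Theorem \ref{Thm: general}. \qed

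We also record a form of this bound that does not assume the representation to be cohomological. It will control the theta lifts of Section \ref{Section: tower}.

\begin{Prop}\label{Prop: block}
Let $V$ be Hermitian or skew-Hermitian of dimension $m$, and let $\pi$ be an irreducible cuspidal representation of $\U(V)(\A)$. Suppose that, at some archimedean place $v$, the component $\pi_v$ is induced from a character of a Levi subgroup of $\GL_m(\cc)$. Then every block of this Levi subgroup has size at most $p(m)$.
\end{Prop}

\begin{proof}
Let $b$ be the partition formed by the block sizes. By Corollary \ref{Cor: local-global}, some $F$-distinguished element has Jordan type $\lambda\leq b^t$. Then $b\leq\lambda^t\leq\beta(m)$ by \eqref{eqn: nu beta}. In particular $b_1\leq p(m)$.
\end{proof}

\subsection{Symplectic and orthogonal groups}
We prove Theorem \ref{Thm: Sp SO}. Let $f$ be $F$-distinguished of Jordan type $\lambda$, and again put $\nu=\lambda^t$. The centralizer of $f$ has dimension
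\[
\tfrac12\sum_j\nu_j^2\pm\tfrac12\sum_{j\text{ odd}}m_j,
\]
with the plus sign for $\Sp(V)$ and the minus sign for $\Spin(V)$ \cite[Section 6.1]{CM}. By Lemma \ref{Lem: multiplicities}, this is at most $\frac12\sum\nu_j^2$ in both cases. By Theorem \ref{Thm: general}, it is enough to show that
\begin{equation}\label{eqn: sum squares}
\sum_j\nu_j^2\leq\tfrac43N^{3/2}+10N.
\end{equation}

Lemma \ref{Lem: multiplicities} gives $\nu_j-\nu_{j+2}=m_j+m_{j+1}\leq4$, and hence $\nu_{j+i}\geq\nu_j-2-2i$ for all $i\geq0$. Let $T_j=\nu_j+\nu_{j+1}+\cdots$. If $\nu_j\geq2$, then $T_j\geq s(\nu_j-2)\geq(\nu_j-2)^2/4$. So $\nu_j\leq2\sqrt{T_j}+2$ for every $j$. As $\nu_j=T_j-T_{j+1}$, we have
\[
\sum_j\nu_j\sqrt{T_j}\leq\sum_j(T_j-T_{j+1})\sqrt{T_{j+1}}+\nu_1\sum_j\left(\sqrt{T_j}-\sqrt{T_{j+1}}\right)\leq\tfrac23N^{3/2}+(2\sqrt N+2)\sqrt N.
\]
Thus $\sum\nu_j^2\leq2N+2\sum\nu_j\sqrt{T_j}\leq\frac43N^{3/2}+6N+4\sqrt N$, which gives \eqref{eqn: sum squares}. \qed

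\section{The Theta Correspondence}\label{Section: theta}

From here on, $E=FE_0$ comes from a CM field.

\subsection{Hecke characters}
Let $F_0$ be the maximal totally real subfield of $E_0$. There is a unitary Hecke character of $E_0$ which restricts to the quadratic character of $E_0/F_0$, and whose archimedean components are $z/|z|$ with respect to a CM type. Let $\mu$ be its composite with the norm from $E$. Then $\mu|_{\A^\times}=\omega$.

For each archimedean place $v$ of $F$, choose an embedding $E\to\cc$ inducing $v$ whose restriction to $E_0$ belongs to the CM type. We use it to identify every unitary group over $F_v$ with a general linear group over $\cc$. A Hecke character of $E$ has \emph{weight} $a\in\frac12\zz$ if its component at each chosen embedding is $(z/|z|)^{2a}$. Thus $\mu$ has weight $\frac12$, and characters of finite order have weight $0$.

Call a finite place $w$ of $F$ \emph{good} if it is inert in $E$ and $\mu_w$ is unramified. There are infinitely many good places, and $\mu_w^2=1$ at each of them.

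\subsection{Towers and first occurrence}
Let $W$ and $V$ have dimensions $n$ and $m$, one of them Hermitian and the other skew-Hermitian. Fix unitary Hecke characters $\chi_V,\chi_W$ of $E$ with $\chi_V|_{\A^\times}=\omega^m$ and $\chi_W|_{\A^\times}=\omega^n$. Together with $\psi$ they define a Weil representation of $\U(W)\times\U(V)$, which we normalize as in \cite{GI}. Its restriction to $\U(W)$ involves $\chi_V$ but not $\chi_W$. We keep both characters fixed as $V$ varies in a Witt tower.

For an irreducible cuspidal representation $\pi$ of $\U(W)(\A)$, let $\Theta_V(\pi)$ be the span of the functions
\[
h\mapsto\int_{\U(W)(F)\backslash\U(W)(\A)}\theta(g,h)\,\overline{\varphi(g)}\,dg,
\]
where $\varphi\in\pi$ and $\theta$ is a theta function. We use the following results.

\smallskip\noindent\textbf{(T1) Tower property} (\cite{R}; see \cite{GQT}). In each Witt tower there is a smallest $V$ with $\Theta_V(\pi)\neq0$, and this lift is cuspidal. Its dimension $\dim V$ is the \emph{first occurrence} of $\pi$. If $\sigma$ is an irreducible summand of the lift, then $\pi_v\otimes\sigma_v$ is a quotient of the local Weil representation at every place $v$.

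\smallskip\noindent\textbf{(T2) Conservation relation} \cite{SZ}. Let $w$ be a finite place not split in $E$. There are two local Witt towers whose dimensions have a given parity. For a fixed $\chi_{V,w}$, the first occurrences of an irreducible representation of $\U(W)(F_w)$ in these two towers add up to $2n+2$.

\smallskip\noindent\textbf{(T3) Local parameters.} Suppose that $\pi_v\otimes\sigma_v$ is a quotient of the local Weil representation, and that $m\geq n$.
\begin{itemize}
\item If $v$ is archimedean, or if all the data are unramified, then the standard parameter of $\sigma_v$ is obtained from that of $\pi_v$ by twisting by $\chi_V^{-1}\chi_W$ and adjoining the characters $\chi_W|\cdot|_E^{i}$ for $i\in I(m-n)$. See \cite{AB}, \cite{K} and \cite{MVW}.
\item If $v$ is finite, then each general linear factor in the cuspidal support of $\sigma_v$ is either the twist by $\chi_V^{-1}\chi_W$ of such a factor for $\pi_v$, or a character $\chi_W|\cdot|_E^x$ with $x\in\frac{m-n-1}2+\zz$. See \cite{K}, \cite{MVW} and \cite{Mi}.
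\end{itemize}
For $m<n$ the same holds with the two groups exchanged.

\smallskip\noindent\textbf{(T4) Inner product formula} (\cite{Y}, \cite{GQT}). Let $L(s,\pi\times\chi_V^{-1})$ be the complete standard $L$-function of the doubling method. If the first occurrence of $\pi$ is $m$, with $n\leq m\leq2n$, then this function does not vanish at $s=(m-n+1)/2$.

\smallskip
The local factors in (T4) are described in \cite{LR} and \cite{Y}. At archimedean and unramified places they are those of the standard parameter. At split places they are products of two Godement--Jacquet factors. At any other place, the factor of a Langlands quotient is the factor of the tempered part times Godement--Jacquet factors of the general linear parts and of their conjugate duals. The factor of a tempered representation is holomorphic for $\operatorname{Re}s\geq\frac12$.

\subsection{Representations of a given type}
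\begin{Def}\label{Def: type}
Let $\chi_1,\ldots,\chi_k$ be unitary Hecke characters of $E$, each restricting to $1$ or $\omega$ on $\A^\times$, and let $b_1+\cdots+b_k=n$. An irreducible cuspidal representation $\pi$ of $\U(W)(\A)$ has \emph{type} $(\chi_j,b_j)_{j\leq k}$ if the following hold.
\begin{enumerate}
\item\label{t1} At archimedean places, $\pi_v$ is induced from the character $\bigotimes_j\chi_{j,v}\circ\det$ of $\prod_j\GL_{b_j}(\cc)$.
\item\label{t2} At almost all finite places, the standard parameter of $\pi_v$ consists of the characters $\chi_j|\cdot|_E^i$ for $i\in I(b_j)$.
\item\label{t3} At every finite place, each general linear factor in the cuspidal support of $\pi_v$ is a character $\chi_j|\cdot|_E^x$ with $x\in\frac{b_j-1}2+\zz$, for some $j$.
\end{enumerate}
The type is \emph{balanced} if each $\chi_j$ has a weight $a_j$, and $I(n)$ is the disjoint union of the sets $a_j+I(b_j)$.
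\end{Def}

Unitary induction for $\GL_m(\cc)$ preserves irreducibility \cite{V}. So the representation in (\ref{t1}) is irreducible, and its parameter is the one listed in (\ref{t2}). By (T1) and (T3), we obtain the following.

\begin{Lem}\label{Lem: type}
Let $\pi$ have type $(\chi_j,b_j)_{j\leq k}$ and first occurrence $m>n$. Then every irreducible summand of the first lift has the type formed by the pairs $(\chi_j\chi_V^{-1}\chi_W,b_j)$ for $j\leq k$ and the pair $(\chi_W,m-n)$.
\end{Lem}

\section{Locating the First Occurrence}\label{Section: tower}

Let $\pi$ be a cuspidal representation of $\U(W)(\A)$ of balanced type $(\chi_j,b_j)_{j\leq k}$, with $\dim W=n\geq1$. Fix an integer $m_0>n$ and a Witt tower containing a space of dimension $m_0$. Suppose that $\chi_V$ has weight $m_0/2$. Let $m$ be the first occurrence of $\pi$ in this tower, so that $m\equiv m_0\pmod2$.

\begin{Lem}\label{Lem: upper}
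We have $m\geq n$. If $m_0^-=n$, then also $m\leq m_0$.
\end{Lem}

\begin{proof}
If $m<n$, then (T3) shows that the parameter of $\pi_v$ at an archimedean place contains the characters $\chi_V|\cdot|_E^i$ for $i\in I(n-m)$. Their exponents in $z$ include one which is at least $m_0/2$. But the type is balanced, so all exponents in $z$ for $\pi_v$ lie in $I(n)$. This is a contradiction.

For the second claim we may assume that $m>n$. By Lemma \ref{Lem: type}, the first lift contains a cuspidal representation whose archimedean components are induced from a character of a Levi subgroup with a block of size $m-n$. Proposition \ref{Prop: block} gives $m-n\leq p(m)$, that is,
\[
m^-\leq n=m_0^-.
\]
By Lemma \ref{Lem: partitions} (\ref{p1}), this forces $m<m_0+2$. Since $m\equiv m_0\pmod 2$, we get $m\leq m_0$.
\end{proof}

The next lemma gives a lower bound of global origin.

\begin{Lem}\label{Lem: central value}
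Suppose that all the $b_j$ have the same parity, that $m_0=n+b_k+1$, and that $L(\frac12,\chi_k\chi_V^{-1})=0$. Then $m\geq m_0$.
\end{Lem}

\begin{proof}
Suppose not. By Lemma \ref{Lem: upper}, $m=n+b$ with $0\leq b\leq b_k-1$ and $b\equiv b_k-1\pmod2$. In particular $m\leq2n$. Put $s_0=(b+1)/2$. We will show that $L(s,\pi\times\chi_V^{-1})$ vanishes at $s_0$, contradicting (T4).

For a large finite set of places $S$ containing the archimedean ones,
\[
L^S(s,\pi\times\chi_V^{-1})=\prod_{j\leq k}\prod_{i\in I(b_j)}L^S(s+i,\chi_j\chi_V^{-1}).
\]
Each $\chi_j\chi_V^{-1}$ has non-zero weight, so every factor on the right is entire. The number $i=-b/2$ belongs to $I(b_k)$, and the corresponding factor vanishes at $s_0$. It remains to check that no local factor at a place of $S$ has a pole at $s_0$.

At an archimedean place, the factor is a product of terms $\Gamma_\cc(s+i+m_0/2-a_j)$ with $i\in I(b_j)$. Since $a_j-i\in I(n)$, the argument of each term is positive at $s_0$.

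Let $v$ be finite. The tempered part contributes no pole, since $s_0\geq\frac12$. A Godement--Jacquet factor whose cuspidal support consists of characters is a product of $L$-factors of some of these characters. By Definition \ref{Def: type} (\ref{t3}), a pole at $s_0$ would therefore require $\xi|\cdot|^{s_0+x}=1$ for a unitary character $\xi$ and some $x\in\frac{b_j-1}2+\zz$. This forces $s_0+x=0$. But
\[
s_0+x\in\tfrac{b+b_j}2+\zz=\tfrac12+\zz,
\]
since $b$ and $b_j$ have opposite parities. So there is no pole.
\end{proof}

\section{Non-Vanishing Statement}\label{Section: nonvanishing}

Let $V$ be the Hermitian space of Theorem \ref{Thm: main} (\ref{part b}), of dimension $n\geq7$. Define
\[
0=n_0<n_1<\cdots<n_t=n,\qquad n_{k-1}=n_k^-,\qquad b_k=n_k-n_{k-1}=p(n_k).
\]
Thus $b_1,\ldots,b_t$ are the parts of $\beta(n)$ in increasing order, and $b_1\in\{1,2\}$. Since $7^-=3$ and $3^-=1$, we have $t\geq3$. By Lemma \ref{Lem: partitions} (\ref{p2}), each $k$ with $1\leq k<t$ falls into one of two cases.
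\begin{itemize}
\item \textbf{Case 1:} $b_{k+1}=b_k+2$.
\item \textbf{Case 2:} $b_{k+1}=b_k+1$, and $b_1,\ldots,b_k$ all have the same parity.
\end{itemize}
In Case 1, the integers $n_{k+1}$ and $n_{k-1}$ have the same parity.

\subsection{The choice of spaces}
Fix distinct good places $w_0,\ldots,w_{t-1}$. We choose spaces $V_k$ of dimension $n_k$, alternately Hermitian and skew-Hermitian, with $V_0=0$ and $V_t=V$, such that:
\begin{enumerate}
\item[(a)] $V_1$ is anisotropic;
\item[(b)] for each $k$ in Case 1, the spaces $V_{k+1}$ and $V_{k-1}$ lie in different Witt towers at $w_k$.
\end{enumerate}
To do so, choose $V_{t-1},V_{t-2},\ldots,V_1$ in this order. For $k\geq2$, condition (b) prescribes the class of $V_{k-1}$ at $w_k$. For $k=1$, it prescribes the class of $V_2$ at $w_1$; the space $V_2$ is at our disposal because $t\geq3$. Condition (a) is automatic if $n_1=1$, and if $n_1=2$ we ask that $V_1$ be anisotropic at $w_0$. Each space is thus subject to at most two conditions, at distinct places. The class of a local space of given positive dimension is determined by its determinant modulo norms, and both values occur. So the conditions can be met by weak approximation.

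\subsection{The cuspidal representations}
\begin{Thm}\label{Thm: construction}
For $1\leq k\leq t$, there is an irreducible cuspidal representation $\pi_k$ of $\U(V_k)(\A)$ such that:
\begin{enumerate}
\item $\pi_k$ has a balanced type $(\chi_j,b_j)_{j\leq k}$ with $\chi_k=\mu^{n_{k-1}}$;
\item at every place, $\pi_k$ occurs in the local theta correspondence with $V_{k-1}$, for the character $\chi_{V_{k-1}}=\mu^{n_{k-1}}$.
\end{enumerate}
\end{Thm}

\begin{proof}
Let $\pi_1$ be the trivial representation. It is cuspidal by (a), it has type $(1,b_1)$, and it is the Weil representation attached to $V_0=0$.

Given $\pi_k$ with $k<t$, we lift it from $W=V_k$ to the tower of $V_{k+1}$. We use the characters
\[
\chi_W=\mu^{n_k},\qquad\chi_V=\mu^{n_{k+1}}\eta,
\]
where $\eta$ is a Hecke character of finite order, trivial on $\A^\times$, to be chosen below. Let $m$ be the first occurrence. Lemma \ref{Lem: upper}, with $m_0=n_{k+1}$, gives $m\leq n_{k+1}$. We claim that $m\geq n_{k+1}$ for a suitable $\eta$.

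\smallskip\noindent\textbf{Case 1:} Take $\eta=1$ and $w=w_k$. Since $w$ is good and $n_{k+1}-n_{k-1}$ is even, the characters $\chi_V$ and $\mu^{n_{k-1}}$ agree at $w$. By (2), the local first occurrence of $\pi_{k,w}$ in the tower of $V_{k-1}$ is at most $n_{k-1}$. By (b) and (T2), its first occurrence in the tower of $V_{k+1}$ is at least
\[
2n_k+2-n_{k-1}=n_k+b_k+2=n_{k+1}.
\]
By (T1), the global first occurrence is no smaller than the local one.

\smallskip\noindent\textbf{Case 2:} Here $\chi_k\chi_V^{-1}=(\mu^{2b_k+1}\eta)^{-1}$. By Lemma \ref{Lem: root number}, we can choose $\eta$ so that the $L$-function of this character vanishes at $\frac12$. Lemma \ref{Lem: central value} then gives $m\geq n_{k+1}$.

\smallskip
In both cases $m=n_{k+1}$, so the first lift lives on $\U(V_{k+1})$. Let $\pi_{k+1}$ be an irreducible summand of it. Property (2) follows from (T1). Lemma \ref{Lem: type} gives the type of $\pi_{k+1}$, whose last character is $\mu^{n_k}$. The weights of the old characters are lowered by $b_{k+1}/2$, and the new one has weight $n_k/2$. The type is balanced because
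\[
I(n_{k+1})=\left(-\tfrac12b_{k+1}+I(n_k)\right)\sqcup\left(\tfrac12n_k+I(b_{k+1})\right).\qedhere
\]
\end{proof}

\subsection{The cohomology classes}
We now prove Theorem \ref{Thm: main} (\ref{part b}). Let $\pi=\pi_t$. Order the blocks so that their weights decrease, and let $P=LU$ be the corresponding standard parabolic subgroup of $\SL_n(\cc)$. As the type is balanced, $2a_j$ is the total size of the blocks after the $j$-th block minus the total size of those before it. This is the exponent of the determinant of that block in the character $\Delta$ of Theorem \ref{Thm: Enright}. So $\pi_v$ restricts to $\pi_P$ on $\SL_n(\cc)$ at every archimedean place. By \eqref{eqn: d beta}, $\dim U=d(n)$.

Choose $\varphi\in\pi$ whose restriction to $\U(V)(F\otimes\mathbb R)$ is non-zero. This group is the product of $G_\infty$ and its center, so $\varphi$ is non-zero on $G_\infty$. Its restriction is a cusp form on $\Gamma\backslash G_\infty$ for some congruence subgroup $\Gamma\subset G(F)$. Hence $\pi_P^{\otimes r}$ embeds in $L^2_{\cusp}(\Gamma\backslash G_\infty)$. By Theorem \ref{Thm: Enright}, $H^q_{\cusp}(\Gamma,\cc)$ contains
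\[
H^{q-r\,d(n)}(L_c^{\,r},\cc),\qquad L_c=\mathrm S\left(\U(b_1)\times\cdots\times\U(b_t)\right).
\]

The cohomology of $L_c$ is an exterior algebra. It has $t-1\geq2$ generators of degree $1$, and generators of degrees $3,5,\ldots,2b_j-1$ for each $j$. When the generators are listed by increasing degree, each degree exceeds the sum of the preceding ones by at most $1$. So $H^i(L_c,\cc)\neq0$ for every $i$ from $0$ to $\dim L_c=n^2-1-2d(n)$. By the K\"unneth formula, $H^q_{\cusp}(\Gamma,\cc)\neq0$ for every $q$ in the range \eqref{eqn: range}. \qed

\appendix
\section{Forcing a Central Value to Vanish}\label{Appendix A}

\begin{Lem}\label{Lem: root number}
Let $\xi$ be a unitary Hecke character of $E$ with $\xi|_{\A^\times}=\omega$. There is a Hecke character $\eta$ of finite order, trivial on $\A^\times$, such that
\[
L(\tfrac12,\xi\eta)=L(\tfrac12,(\xi\eta)^{-1})=0.
\]
\end{Lem}

\begin{proof}
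For any such $\eta$ we have $(\xi\eta)^{-1}=(\xi\eta)^c$. So the two $L$-functions coincide and the root number is $\pm1$. If $\varepsilon(\frac12,\xi)=-1$, take $\eta=1$. Otherwise it suffices to find $\eta$ which changes the sign.

Choose $\tau\in E^\times$ of trace zero, and compute local root numbers with $\Psi(x)=\psi(\Tr(\tau x))$. Let $v$ be a place of $F$ that splits in $E$; this includes the archimedean places. At the two places above $v$, both the multiplicative and the additive characters are mutually inverse. So the product of the two local root numbers is $1$, for $\xi$ and for $\xi\eta$.

Choose an inert place $u$ of odd residue characteristic at which $\xi$ and $\psi$ are unramified and $\tau$ is a unit. Let $Q$ be the cardinality of the residue field of $F_u$. We may assume that $Q+1$ has an odd prime factor $l$, since the places where $Q+1$ is a power of $2$ have density zero. Let $\theta$ be a tame character of order $l$ of the units of $E_u$. Then $\theta^c=\theta^Q=\theta^{-1}$.

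If a unit of $E$ is not an $l$-th power, then by the Chebotarev density theorem it is not an $l$-th power modulo infinitely many primes of degree one. So there is a finite set $\Sigma$ of primes of $E$, all split over $F$, such that $\calo_E^\times/\calo_E^{\times l}$ injects into the product over $\Sigma$ of the multiplicative groups of the residue fields modulo $l$-th powers. We can therefore multiply $\theta$ by tame characters at the primes of $\Sigma$ to obtain a character trivial on $\calo_E^\times$. It extends to a Hecke character $\eta_0$ of finite order, unramified outside $\Sigma\cup\{u\}$.

Put $\eta=\eta_0/\eta_0^c$. It is trivial on $\A^\times$. At a non-split place other than $u$, the character $\eta_0$ is unramified, hence $c$-invariant, so $\eta$ is trivial there. At $u$, its restriction to the units is $\theta^2$, so it has conductor exponent $1$.

By the theorem of Fr\"ohlich and Queyrut \cite{FQ}, $\varepsilon(\frac12,\eta_u,\psi_u\circ\Tr)=\eta_u(\tau)$. Hence $\varepsilon(\frac12,\eta_u,\Psi_u)=\eta_u(\tau^2)=1$. The character $\xi_u$ is unramified and takes the value $-1$ on a uniformizer. Therefore
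\[
\varepsilon(\tfrac12,\xi_u\eta_u,\Psi_u)=-1,\qquad\varepsilon(\tfrac12,\xi_u,\Psi_u)=1 .
\]
No other place of $F$ changes its contribution, so the global root number changes sign.
\end{proof}

\end{document}
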